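\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_{p}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Curves and Obstructions]{Curves and Obstructions: Rigid representatives of cycles on $K$-trivial threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ambient cohomology annihilates obstructions, but this principle moves a cycle only when the cycle has a semiregular representative. We construct such representatives, up to rational equivalence and complete intersections, for all one-cycles on all $K$-trivial threefolds over $\Qbar$. On a Calabi--Yau threefold over $\Qbar$ or $\Fbar$, the Chow group of one-cycles is generated by infinitesimally rigid stable maps. Consequently every one-cycle over $\Fbar$ lifts to any projective lifting of the threefold, and every $K$-theory class on a truncation of a Witt lifting extends to the whole lifting.
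\end{abstract}

\maketitle

\section{Introduction}

This paper supplies an ingredient which the theory of semiregularity has to assume. In \cite{C1} Clemens shows that the obstructions to deforming a submanifold pair to zero with ambient cohomology (see also \cite{B}, \cite{BF}, \cite{Pr}). To conclude that the submanifold really moves, one needs this pairing to detect every obstruction. Bloch raised the problem of finding representatives of cycle classes with that property \cite[\S 7]{B}. Beyond divisors they have been found one construction at a time, most notably by Markman \cite{Ma}. We give a general construction for curves on threefolds with trivial canonical bundle, the setting of \cite{C2}, and we carry it out in the Chow group.

Everything rests on the following principle.

\begin{quote}
On a $K$-trivial threefold the obstructions to moving a curve are dual to its first-order motions. So a curve which has been fastened in place, by exactly as many incidence conditions as it has motions, is unobstructed.
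\end{quote}

The difficulty is to find something to fasten it to. The only curves available on an arbitrary threefold are complete intersections. These move too, and the curves to which they are fastened must in turn be held. There is also an arithmetic constraint, since a rigid curve is defined over every algebraically closed field over which the threefold is defined.

We say that an algebraically closed field $k$ is \emph{minimal} for a $k$-variety $X$ if $k=\Fbar$, or if $k$ has characteristic zero and finite transcendence degree and the Kodaira--Spencer map
\begin{equation*}
\mathrm{Der}(k)\rightarrow H^{1}(T_{X})
\end{equation*}
is injective. Thus $\Qbar$ is always minimal. By a theorem of Buium \cite{Bu}, every complex projective manifold descends to a minimal field, namely its smallest algebraically closed field of definition. Over a minimal field the fastening can always be done. There are three cases.

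\begin{quotation}
Case One (Theorems \ref{main} and \ref{chow}): Let $X$ be a Calabi--Yau threefold over a minimal field. Every smooth curve in $X$ is a component of an infinitesimally rigid stable map whose other components are complete intersections. The group $\CH^{2}(X)$ is generated by infinitesimally rigid stable maps.

Case Two (Theorem \ref{vhc}): Let $X$ be any $K$-trivial threefold over a minimal subfield of $\mathbb{C}$, for example an abelian threefold over $\Qbar$. Up to a multiple of the square of the polarization, every element of $\CH^{2}(X)$ is the class of a semiregular curve. It extends, \'etale locally, over any smooth family in which its cohomology class stays of Hodge type.

Case Three (Theorems \ref{lift} and \ref{kzero}): Let $\XX$ be a smooth projective lifting to $W(\Fbar)$ of a Calabi--Yau threefold $X$, and let $X_{n}$ be its reduction modulo $p^{n}$. Then
\begin{equation*}
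\CH^{2}(\XX)\rightarrow \CH^{2}(X)\qquad\text{and}\qquad K_{0}(\XX)\rightarrow K_{0}(X_{n})
\end{equation*}
are surjective, for every $p$ and every $n$.
\end{quotation}

All coefficients are integral. For example, the lines on the Fermat quintic move in one-parameter families \cite{AK}. Such a line is a component of an infinitesimally rigid stable map if and only if it is defined over $\Qbar$.

Case Three concerns the algebraization problem of Bloch, Esnault and Kerz. They divide the variational Hodge conjecture into lifting a class to $\varprojlim K_{0}(X_{n})$, which they treat by Hodge theory, and passing from there to $K_{0}(\XX)$, for which no general method is known \cite{BEK1}. In equal characteristic zero they show that the second step can fail \cite{BEK2}. Case Three says that for Calabi--Yau threefolds over $W(\Fbar)$ the image of $K_{0}(\XX)$ is dense in the limit.

Rigid curves have previously been constructed on particular threefolds, chiefly general complete intersections (\cite{C0}, \cite{Ky}, \cite{Kn}, \cite{Z}, \cite{R}). Voisin \cite{V} uses Noether--Lefschetz loci to produce infinitely many cycles which move with a non-rigid Calabi--Yau threefold. The results above start instead from a prescribed cycle. Removing obstructions by attaching curves is a standard device when there are free rational curves \cite{GHS}. Koll\'ar and Tian \cite{KT} combine it with the attachment of complete intersections to prove that specialization of one-cycles modulo algebraic equivalence is bijective for varieties separably rationally connected in codimension one. Encoding arithmetic in incidences goes back to von Staudt and Mn\"ev \cite{Mn}. Paranjape \cite{P} and Easton and Vakil \cite{EV} use it to obtain Belyi-type rigidity theorems.

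Three limits should be stated. First, our curves are unramified over $X$ and are embedded only in $X\times\PP^{M}$; their components may cross or coincide in $X$ without being glued. Second, the cohomological versions of Cases Two and Three follow from the Lefschetz theorems, so the content lies in the homologically trivial cycles. Third, some hypothesis on the canonical class is needed. The normal bundle of a curve $D$ in a threefold has Euler characteristic $-K_{X}\cdot D$, so there is no semiregular curve at all if $K_{X}$ is ample and $h^{2,0}=0$.

The proof uses a dictionary between the projective geometry of a very ample system $|H|$ and curves on $X$:
\begin{equation*}
\begin{array}{ccc}
\text{a line }\ell\text{ in }|H| & \leftrightarrow & \text{its base curve }G_{\ell}\\
\text{two lines which meet} & \leftrightarrow & \text{two curves with }H^{3}\text{ common points}\\
\text{a motion of a configuration} & \leftrightarrow & \text{a deformation of a nodal curve.}
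\end{array}
\end{equation*}
On the left one can force every first-order motion to come from a linear map and a derivation of $k$. A few more nodes on the right force that derivation to preserve $X$, and so to vanish.

Part \ref{part1} sets up the dictionary. Part \ref{part2} proves the three cases. Two lemmas on general position and the von Staudt calculus are collected in Part \ref{part3}.

As to notation, $X$ is a smooth connected projective threefold over an algebraically closed field $k$, with a nowhere vanishing three-form $\Omega$. We call it Calabi--Yau if also $H^{1}(\OO_{X})=H^{0}(T_{X})=0$. The line bundle $H$ is a power of a given ample bundle, so high that $H$ and $H^{2}$ have no higher cohomology and $|H|$ separates the first-order neighborhoods of any two points. By duality
\begin{equation}
H^{i}(H^{-1})=H^{i}(H^{-2})=0\qquad (i<3). \label{van}
\end{equation}
We put $V=H^{0}(H)$, $r=\dim V\geq 8$, $h=c_{1}(H)$ and $d=h^{3}$. Points, lines and planes of $P=|H|$ are identified with subspaces of $V$.

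\part{Networks of complete intersections}\label{part1}

\section{Networks and their normal bundles}

\begin{definition}
A \emph{network} consists of finitely many unramified maps $f_{j}:D_{j}\rightarrow X$ from smooth connected projective curves, together with a finite set of \emph{nodes}. A node $e$ is a pair of points $p\in D_{i}$, $q\in D_{j}$, with $i\neq j$, having the same image $x$ and distinct tangent lines $T_{p},T_{q}\subset T_{x}X$. No point may belong to two nodes.
\end{definition}

Gluing at the nodes gives a nodal curve $D$, possibly disconnected, and an unramified stable map $f:D\rightarrow X$. Its normal bundle $N_{f}$ is the dual of the kernel of $f^{*}\Omega_{X}^{1}\rightarrow\Omega_{D}^{1}$, and $H^{0}(N_{f})$ is the space of first-order deformations of $f$. The bundle $N_{f}$ has rank two and determinant $\omega_{D}$, so
\begin{equation}
N_{f}\cong N_{f}^{\vee}\otimes\omega_{D},\qquad H^{1}(N_{f})\cong H^{0}(N_{f})^{\vee}. \label{dual}
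\end{equation}
We call the network \emph{taut} if $H^{0}(T_{X})\rightarrow H^{0}(N_{f})$ is surjective. When $H^{0}(T_{X})=0$ this means that $f$ is infinitesimally rigid, and then $H^{1}(N_{f})=0$.

Let $N_{j}$ be the normal bundle of $f_{j}$. Each node gives a linear functional
\begin{equation*}
\Phi_{e}:\bigoplus\nolimits_{j}H^{0}(N_{j})\rightarrow T_{x}X/(T_{p}+T_{q}),\qquad (w_{j})\mapsto w_{i}(p)-w_{j}(q).
\end{equation*}
An element killed by every $\Phi_{e}$ is a \emph{flex}. Vector fields on $X$ induce flexes, which we call trivial.

\begin{lemma}\label{residue}
If the $\Phi_{e}$ are linearly independent, then $H^{0}(N_{f})$ is the space of flexes.
\end{lemma}

\begin{proof}
At a node choose formal coordinates $x,y,z$ such that the branches are the $x$- and $y$-axes and $\Omega=dx\wedge dy\wedge dz$ at the origin. A section $v$ of $N_{f}$ sends the equations $xy$ and $z$ to functions $\alpha$ and $\beta$ on $D$. On the two branches it induces the normal fields
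\begin{equation*}
\frac{\alpha}{x}\,\partial_{y}+\beta\,\partial_{z},\qquad \frac{\alpha}{y}\,\partial_{x}+\beta\,\partial_{z}.
\end{equation*}
Thus $v$ gives rational sections $v_{j}$ of the $N_{j}$. Put $\varepsilon_{e}=\alpha(0)$. The sections $v$ with all $\varepsilon_{e}=0$ are exactly the flexes.

For any $w\in\bigoplus H^{0}(N_{j})$, the rational one-form $\Omega(v_{j},w_{j},\cdot)$ has residue $\varepsilon_{e}\,dz(w)$ on the first branch and $-\varepsilon_{e}\,dz(w)$ on the second. The residue theorem on all the $D_{j}$ gives
\begin{equation*}
\sum\nolimits_{e}\varepsilon_{e}\,dz(\Phi_{e}(w))=0.
\end{equation*}
By independence every $\varepsilon_{e}$ vanishes.
\end{proof}

\begin{corollary}\label{prune}
Suppose all flexes of a network are trivial. Keep a set of nodes whose functionals form a basis of the span of the $\Phi_{e}$, and unglue the others. The resulting network is taut.
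\end{corollary}

\section{Pencils and ties}

A point $z\in P$ is \emph{good} if its surface $S_{z}$ is smooth. A line $\ell\subset P$ is \emph{good} if its base scheme $G_{\ell}$ is a smooth curve. By \eqref{van} this curve is connected. Its normal bundle has
\begin{equation*}
H^{0}(N_{G_{\ell}})=\Hom(\ell,H^{0}(G_{\ell},H)),
\end{equation*}
where a normal field $w$ corresponds to $s\mapsto ds(w)$. We write $\varphi_{\ell}$ for the homomorphism which a flex assigns to a component $G_{\ell}$.

Put $Q=H^{1}(\OO_{X})$. On an affine cover choose cocycles $c_{\eta}$ depending linearly on $\eta\in Q$. Since $H^{1}(H)=0$, we can choose $0$-cochains $b_{\eta}(s)$ of $H$, bilinear in $\eta$ and $s\in V$, with coboundary $c_{\eta}s$. Then $b_{\eta}(s)$ restricts to a global section of $H$ on any subscheme where $s$ vanishes.

\begin{lemma}\label{koszul}
Let $L\subset V$ have dimension two or three, and suppose its base scheme $B$ has codimension $\dim L$. The map
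\begin{equation*}
V/L\oplus (L\otimes Q)\rightarrow H^{0}(B,H),\qquad (t,s\otimes\eta)\mapsto (t+b_{\eta}(s))|_{B},
\end{equation*}
is injective. It is bijective if $\dim L=2$.
\end{lemma}

\begin{proof}
By the Koszul complex and \eqref{van}, $H^{0}(I_{B}\otimes H)=L$, and the map $L\otimes Q\rightarrow H^{1}(I_{B}\otimes H)$ is injective, and bijective if $\dim L=2$. This map is the composite of $s\otimes\eta\mapsto b_{\eta}(s)|_{B}$ with the connecting homomorphism, whose kernel is $V/L$.
\end{proof}

Suppose two distinct good lines $\ell,m$ meet at a point $z$, and that the base scheme $G_{\ell}\cap G_{m}$ of the plane $\ell+m$ consists of $d$ reduced points. To \emph{tie} $\ell$ to $m$ is to make all these points nodes. If in a network $\ell$ is tied to both $m$ and $m'$, the two sets of nodes are disjoint. Hence $\ell,m,m'$ are not coplanar.

\begin{lemma}\label{cluster}
Suppose a network contains lines $\lambda_{1},\ldots,\lambda_{t}$ through $z$, with $t\geq 3$ and with $\lambda_{i}$ tied to $\lambda_{j}$ whenever $0<|i-j|\leq 2$. Suppose it contains further lines through $z$, each tied to two of the $\lambda_{i}$. Then each flex determines
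\begin{equation*}
v_{z}\in\Hom(z,V/z),\qquad \eta_{z}\in Q,
\end{equation*}
such that, for $s\in z$ and for all these lines $\ell$,
\begin{equation*}
\varphi_{\ell}(s)=(v_{z}(s),\,s\otimes\eta_{z})\in V/\ell\oplus(\ell\otimes Q).
\end{equation*}
\end{lemma}

\begin{proof}
Fix $0\neq s\in z$. At a node of a tie between $\ell$ and $m$, the two tangent lines span $\ker ds$. So the tie says that $\varphi_{\ell}(s)=\varphi_{m}(s)$ on $G_{\ell}\cap G_{m}$. By Lemma \ref{koszul} the second components are equal and lie in $(\ell\cap m)\otimes Q=z\otimes Q$. This gives $\eta_{z}$.

The first components agree modulo $\ell+m$. The lines $\lambda_{1},\lambda_{2},\lambda_{3}$ give three independent directions in $V/z$. Writing vectors in a basis which contains these directions, we see that the three first components come from a unique element $v_{z}(s)$ of $V/z$. Every other line $\ell$ is tied to two earlier lines $m,m'$. Its first component differs from $v_{z}(s)$ by an element of $(\ell+m)\cap(\ell+m')=\ell$.
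\end{proof}

\section{Configurations}

From now on $k$ is $\Fbar$, or has characteristic zero and finite transcendence degree. For Case Three we must work over a truncated Witt ring, so we put
\begin{equation*}
A=W_{n}(k)\ \text{ if }k=\Fbar,\qquad A=k\ \text{ otherwise}.
\end{equation*}
We fix a smooth projective $X_{A}$ over $A$ which, together with $H$, lifts $X$. Then $V_{A}=H^{0}(X_{A},H)$ is free and reduces to $V$. A network over $A$ consists of smooth projective $A$-curves mapping to $X_{A}$, glued along pairs of sections with the same image, whose reduction is a network. The words good, taut and flex always refer to the reduction. Except in Theorem \ref{kzero}, one may take $A=k$.

\begin{definition}
A \emph{configuration} is a finite indexed family $Z$ of points of $\PP(V_{A})$ together with a set of \emph{bars}. A bar is a set of two or three members of $Z$ which lie on a line over $A$ and have distinct reductions. The configuration is \emph{good} if its points and the lines of its bars are good. It is \emph{connected} if any two members are joined by a chain of three-point bars.

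A \emph{motion} is a family $v_{z}\in\Hom(z,V/z)$, $z\in Z$, such that for each bar, with line $\ell$, the $v_{z}$ at its points are induced modulo $\ell$ by one element of $\Hom(\ell,V/\ell)$.
\end{definition}

A \emph{connection} is an additive map $\nabla:V\rightarrow V$ with $\nabla(cs)=c\nabla s+\delta(c)s$ for some derivation $\delta$ of $k$. In a basis it has the form $\nabla=a+\delta$, where $a$ is linear and $\delta$ acts on coordinates. If $k=\Fbar$, then $\delta=0$. Every connection induces a motion $v_{z}(s)=\nabla s$. The following converse is proved in \S\ref{staudt}.

\begin{proposition}\label{config}
Every finite set of good points of $\PP(V_{A})$ is contained in a good connected configuration all of whose motions are induced by connections.
\end{proposition}

\section{Realization of a configuration}

We must now turn a configuration into a network. We cannot simply tie the bars to each other. Three coplanar lines would use the same nodes, and pairwise incidence in a plane does not force lines to be concurrent. We therefore add lines running to a fixed set of general points. That set has to be chosen before the configuration, since the configuration is what holds it in place.

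\begin{proposition}\label{realize}
There is a finite set $Y_{0}$ of good points of $\PP(V_{A})$ with the following property. Let $Z\supseteq Y_{0}$ be a good connected configuration whose motions are induced by connections. For each bar, let at most one point of its curve $G_{\ell}$ be reserved. Then there is a network over $A$ such that:

i) every component is a curve $G_{\ell}$ with $\ell$ good;

ii) each bar gives a component, with no node at its reserved point;

iii) for every flex there are a connection $\nabla$ and an element $\eta\in Q$ such that, on every component,
\begin{equation}
\varphi_{\ell}(s)=(\nabla s+b_{\eta}(s))|_{G_{\ell}}\qquad (s\in\ell). \label{form}
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: hubs.} Put $c=12d$. Bertini's theorem gives the following two statements.

(a) Given a good point $z$, at most three distinct good lines $m_{1},m_{2},m_{3}$ through $z$, one further line, and at most $3c$ points of $X$, a general $u\in P$ has these properties. It is different from $z$ and is off the further line. The line $zu$ is good. The surface $S_{u}$ cuts each $G_{m_{i}}$ transversally, and it misses the given points and the finite sets $G_{m_{i}}\cap G_{m_{j}}$.

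(b) Given a good line $m$ and at most $c$ points of $X$, a general $(w_{-2},\ldots,w_{2})\in P^{5}$ has this property. The surface $S_{w_{0}}$ cuts $G_{m}$ transversally, in points which are different from the given ones and lie on none of the other four surfaces.

The data in (a) and (b) vary in finitely many families of finite type. Take $N$ a large multiple of five, and general points $u_{i},u_{i}'\in P$ for $i\in\mathbb{Z}/N$, called \emph{hubs}. By Lemma \ref{uniform}, for \emph{all} data, the conclusion of (a) holds for at least six of the $u_{i}$. Likewise the conclusion of (b) holds for some five consecutive $u_{i}$ and for some five consecutive $u_{i}'$. Moreover the hubs and the lines joining them are good, any three of their surfaces meet transversally, and no four have a common point. In particular any four hubs are linearly independent.

Through each hub choose two general lines, called \emph{stays}, and on each stay choose two general points. Lift the hubs, the stays and these points compatibly to $A$. Let $Y_{0}$ be the set of points chosen on the stays. Given $Z$, we add the stays to it as two-point bars. This does not change its motions.

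\emph{Step 2: stars.} Begin with one component for each bar. Treat the members $z$ of $Z$ in turn. Let $\ell_{1},\ldots,\ell_{q}$ be the bars containing $z$. We successively add new components $\lambda_{1},\ldots,\lambda_{2q+3}$, each a line joining $z$ to some hub $u_{i}$. We tie $\lambda_{j}$ to those of
\begin{equation*}
\lambda_{j-1},\qquad\lambda_{j-2},\qquad\ell_{\lceil j/2\rceil}
\end{equation*}
which exist.

To choose the hub, apply (a) to these lines and to the nodes and reserved points already on their curves. As the further line take the next bar $\ell_{\lceil j/2\rceil+1}$, if there is one. This keeps the three lines distinct at later steps. The conclusion of (a) says that the new ties exist and that no point is used twice. No component receives more than seven ties in this step and the next, so the bound on the number of points is respected.

We also require that the line $zu_{i}$ contain none of $u_{i\pm 1},u_{i\pm 2}$. Since any four hubs are independent, this excludes at most five values of $i$. So a suitable hub exists.

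\emph{Step 3: the lines between hubs.} Take $t$ copies of every line $u_{i}u_{j}'$, with $t$ large, arranged in $t$ layers. At $u_{i}$, order the lines through it first by layer and then by $j=1,\ldots,N$. Tie each line to its two predecessors. Do the same at each $u_{j}'$. The nodes on a copy of $u_{i}u_{j}'$ are cut out by some of the surfaces of the eight hubs
\begin{equation}
u_{i\pm 1},\quad u_{i\pm 2},\quad u_{j\pm 1}',\quad u_{j\pm 2}', \label{eight}
\end{equation}
each used at most once. By the choice of hubs these sets of nodes are disjoint.

Now let $m$ be a line from Step 2, or a stay, and let $u_{i}$ be its hub. (A stay through $u_{j}'$ is treated symmetrically.) Apply (b) to $m$, to the nodes already on $G_{m}$, and to the at most $4d$ points where $G_{m}$ meets the surfaces of $u_{i\pm 1},u_{i\pm 2}$. We obtain $j$ such that the surface of $u_{j}'$ cuts $G_{m}$ transversally, away from the existing nodes and from all the surfaces of \eqref{eight}. So we may tie $m$ to a copy of $u_{i}u_{j}'$ which has not yet been used in this way. Do this twice for each $m$. There are enough copies if $t$ is large.

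Every line in the construction is spanned by two points over $A$, and tied lines share such a point. The base scheme of the plane of a tie is finite and \'etale over $A$, hence is a union of $d$ sections. So we have a network over $A$ satisfying i) and ii).

\emph{Step 4: flexes.} Given a flex, Lemma \ref{cluster} provides $(v_{z},\eta_{z})$ at each member of $Z$ and at each hub. The $v_{z}$ with $z\in Z$ form a motion, so they are induced by a connection $\nabla$. An endomorphism of a two-dimensional space with three eigenlines is scalar. Hence $\eta_{z}$ is constant on each three-point bar, and so has one value $\eta$ on all of $Z$.

Both sides of \eqref{form} are linear in $s$. So \eqref{form} holds on a line as soon as it holds at two of its points. It therefore holds on all bars, including the stays. Two distinct stays pass through each hub $u$, so $v_{u}$ is induced by $\nabla$ and $\eta_{u}=\eta$. Every remaining line joins a hub to a member of $Z$ or to another hub.
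\end{proof}

\part{Rigidity and obstructions}\label{part2}

\section{Rigidification of a curve}

\begin{theorem}\label{main}
Let $k$ be minimal for $X$. Let $C\rightarrow X_{A}$ be an unramified map from a smooth projective curve over $A$, not necessarily connected. Then there are taut networks $D'$ and $D$ over $A$ such that the components of $D'$ are smooth complete intersections of two members of $|H|$, and $D$ is obtained by attaching $C$ to $D'$.
\end{theorem}

\begin{proof}
We first choose the bars which will be attached to $X$ and to $C$. Since $|H|$ separates first-order neighborhoods, two general sections vanishing at a point $x$, with prescribed independent differentials there, are good and span a good line.

Embed $X$ in the dual projective space $P^{\vee}$, with normal bundle $N_{X}$. A conormal vector at $x\in X$ is a section $\sigma\in V$ with $\sigma(x)=0$ and $d\sigma(x)=0$ on $X$. Choose finitely many pairs $(x,\sigma)$ such that a section of $N_{X}$ killed by all of them is zero. For each pair take general sections $s,t,t'$ vanishing at $x$, and put
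\begin{equation}
s'=s-\sigma,\qquad \ell=\langle s,t\rangle,\qquad \ell'=\langle s',t'\rangle. \label{anchor}
\end{equation}
The curves $G_{\ell}$ and $G_{\ell'}$ pass through $x$. Their tangent lines are distinct and span $\ker ds=\ker ds'$.

Similarly choose finitely many distinct points $p\in C$, with conormal vectors $\xi$, such that a section of $N_{C}$ killed by all of them is zero. Let $x$ be the image of $p$. Take general sections $s,t$ vanishing at $x$, with $ds(x)=\xi$, and put
\begin{equation}
m=\langle s,t\rangle. \label{pin}
\end{equation}
The tangent lines of $C$ and $G_{m}$ at $x$ are distinct and span $\ker\xi$.

Lift the points $x$ of \eqref{anchor} to $X_{A}$ and the points $p$ to $C$. Lift all the spanning sections so that they vanish at the corresponding lifted points. Apply Proposition \ref{config} to these sections together with $Y_{0}$. Add the lines \eqref{anchor} and \eqref{pin} as two-point bars, reserving $x$ on each, and apply Proposition \ref{realize}. Finally glue $G_{\ell}$ to $G_{\ell'}$ at $x$ for each pair \eqref{anchor}. We claim that all flexes of the resulting network are trivial.

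Such a flex has the form \eqref{form}. Choose a basis of $V$ and write $\nabla=a+\delta$. The local maps $s\mapsto as+b_{\eta}(s)$ from $V$ to $H$ differ on overlaps by multiplication by a function. By the Euler sequence they define
\begin{equation*}
\nu\in H^{0}(X,T_{P^{\vee}}|_{X}).
\end{equation*}
Applying $\delta$ to the coefficients of the equations $F$ of $X$ defines a section $n_{\delta}:F\mapsto F^{\delta}|_{X}$ of $N_{X}$. Its image in $H^{1}(T_{X})$ is, up to sign, the Kodaira--Spencer class of $\delta$.

The node between $G_{\ell}$ and $G_{\ell'}$ says that $\varphi_{\ell}(s)(x)=\varphi_{\ell'}(s')(x)$, that is,
\begin{equation}
(a\sigma+b_{\eta}(\sigma))(x)+(\delta\sigma)(x)=0. \label{node}
\end{equation}
The first term is $\langle\sigma,\nu(x)\rangle$. For the second, let $(x_{i})$ be homogeneous coordinates of $x$. Choose an equation $F$ of $X$ whose partial derivatives at $(x_{i})$ are the coordinates $\sigma_{i}$ of $\sigma$. Applying $\delta$ to $\sum\sigma_{i}x_{i}=0$ and to $F(x)=0$ gives
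\begin{equation*}
(\delta\sigma)(x)=\sum\delta(\sigma_{i})x_{i}=-\sum\sigma_{i}\delta(x_{i})=F^{\delta}(x)=\langle\sigma,n_{\delta}(x)\rangle .
\end{equation*}
By \eqref{node} and the choice of the pairs $(x,\sigma)$, the image of $\nu$ in $H^{0}(N_{X})$ is $-n_{\delta}$. So the Kodaira--Spencer class of $\delta$ vanishes. Since $k$ is minimal, $\delta=0$. Then $\nu$ is tangent to $X$, and \eqref{form} says that the flex is induced by $\nu$. This proves the claim.

Now attach $C$ to the curves \eqref{pin} at the chosen points $p$. After subtracting a trivial flex, a flex of the enlarged network vanishes on all the complete intersections. Its component on $C$ is then killed by all the $\xi$, and so vanishes too.

Choose a basis among the functionals of the nodes not on $C$. Extend it by nodes on $C$ to a basis of the span of all the functionals. Corollary \ref{prune}, applied before and after attaching $C$, gives $D'$ and $D$.
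\end{proof}

\section{Generation of the Chow group}

We use Kleiman's Bertini theorem \cite{Kl}, valid in all characteristics. If $E$ is a bundle of rank $\rho\geq 2$ on $X$ and $b\gg 0$, then $\rho-1$ general sections of $E\otimes H^{b}$ become dependent along a smooth curve of class $c_{2}(E\otimes H^{b})$.

\begin{theorem}\label{chow}
Let $k$ be minimal for $X$.

i) Every element of $\CH^{2}(X)$ is $f_{*}[D]-mh^{2}$ for some taut network $f:D\rightarrow X$ and some integer $m$.

ii) If $H^{0}(T_{X})=0$, then $\CH^{2}(X)$ is generated by the classes of infinitesimally rigid stable maps.

iii) If $H^{0}(T_{X})=0$ and $K\supseteq k$ is algebraically closed, then a smooth connected curve in $X_{K}$ is a component of an infinitesimally rigid stable map if and only if it is defined over $k$.
\end{theorem}

\begin{proof}
The structure sheaf of a curve $\Gamma$ has $c_{1}=0$ and $c_{2}=-[\Gamma]$. So any $z\in\CH^{2}(X)$ is $c_{2}$ of a virtual bundle $E_{1}-E_{2}$ with $c_{1}=0$. Write $E_{2}$ as a quotient of a sum of copies of some $H^{-b}$, with kernel $E_{3}$. The bundle $E=E_{1}\oplus E_{3}\oplus\OO_{X}^{2}$ has $c_{1}(E)\in\mathbb{Z}h$ and $c_{2}(E)\in z+\mathbb{Z}h^{2}$. Twisting by powers of $H$ preserves both properties. By Kleiman's theorem, $z\in[C]+\mathbb{Z}h^{2}$ for a smooth curve $C$. Theorem \ref{main} now gives i).

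In the same theorem $[C]=f_{*}[D]-f_{*}[D']$. Since $h^{2}$ is also the class of a smooth curve, ii) follows.

For iii), the moduli stack of stable maps is locally of finite type over $k$, so its isolated points are defined over $k$. The converse is Theorem \ref{main}.
\end{proof}

\section{Semiregularity}

Let $f:D\rightarrow X$ be a network. Embed $D$ in $\PP^{M}$ by a very ample line bundle with $H^{1}=0$. Together with $f$ this embeds $D$ in $X\times\PP^{M}$ as a local complete intersection, whose normal bundle $N$ fits into
\begin{equation*}
0\rightarrow T_{\PP^{M}}|_{D}\rightarrow N\rightarrow N_{f}\rightarrow 0.
\end{equation*}
The Euler sequence gives $H^{1}(T_{\PP^{M}}|_{D})=0$, so that
\begin{equation}
H^{1}(N)=H^{1}(N_{f}). \label{graph}
\end{equation}

\begin{lemma}\label{semireg}
If $f$ is taut, then $D\subset X\times\PP^{M}$ is semiregular in the sense of Bloch.
\end{lemma}

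\begin{proof}
For a curve, the dual of the semiregularity map is the natural map
\begin{equation*}
H^{0}(\Omega_{X\times\PP^{M}}^{2})\rightarrow H^{0}(N^{\vee}\otimes\omega_{D}).
\end{equation*}
By \eqref{graph} and \eqref{dual} its target is $H^{0}(N_{f})$. It takes the two-form $\Omega(\theta,\cdot,\cdot)$ to the normal field induced by the vector field $\theta$, up to sign, as one checks on the smooth locus of $D$. So it is surjective.
\end{proof}

\begin{theorem}\label{vhc}
Let $\XX\rightarrow S$ be a smooth projective family over a smooth complex variety. Suppose the fiber at $s\in S$ is $X_{\mathbb{C}}$, where $X$ is a $K$-trivial threefold over a minimal field $k\subset\mathbb{C}$. Let $z\in\CH^{2}(X)$ have a cohomology class which remains of Hodge type near $s$. Then there are an \'etale neighborhood $(S',s')$ of $s$ and a cycle on $\XX\times_{S}S'$ whose restriction to the fiber at $s'$ is $z$ in $\CH^{2}(X_{\mathbb{C}})$.
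\end{theorem}

\begin{proof}
The restriction of a relative polarization is algebraically equivalent to an ample bundle defined over $k$. That bundle extends over an \'etale neighborhood of $s$, because the relative $\mathrm{Pic}^{0}$ is smooth. Take $H$ to be a high power of it, and write $z=f_{*}[D]-mh^{2}$ as in Theorem \ref{chow}. It remains to extend $D$.

The class of $D$ in $X_{\mathbb{C}}\times\PP^{M}$ is the sum of $f_{*}[D]$ and a multiple of a line in $\PP^{M}$, so it remains of Hodge type. Bloch's theorem \cite[Theorem 7.1]{B} says that a semiregular local complete intersection whose class remains of Hodge type extends to a flat family over the formal neighborhood of $s$. By Lemma \ref{semireg} it applies to $D$. By Artin approximation \cite{Ar}, the relative Hilbert scheme has a section through $[D]$ over an \'etale neighborhood. Push the resulting family of curves forward to $\XX\times_{S}S'$.
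\end{proof}

Every cycle on $X_{\mathbb{C}}$ is algebraically equivalent to one defined over $k$. So, modulo algebraic equivalence, Theorem \ref{vhc} applies to all cycles on all complex $K$-trivial threefolds.

\section{Lifting to characteristic zero}

\begin{theorem}\label{lift}
Let $\XX$ be smooth and projective over a henselian discrete valuation ring $R$ with fraction field $K$ and residue field $k$. Suppose that the special fiber $X$ is a $K$-trivial threefold with $H^{0}(T_{X})=0$, and that $k$ is minimal for $X$. Then the restriction $\CH^{2}(\XX)\rightarrow\CH^{2}(X)$ and the specialization $\CH^{2}(\XX_{K})\rightarrow\CH^{2}(X)$ are surjective.
\end{theorem}

\begin{proof}
By Theorem \ref{chow} and its proof, it suffices to lift the class of a taut network $D$. By \eqref{dual} and \eqref{graph}, the curve $D\subset X\times\PP^{M}$ has $H^{1}(N)=0$. So the Hilbert scheme of $\XX\times\PP^{M}$ is smooth over $R$ at $[D]$, and Hensel's lemma lifts $D$ to a flat family of curves. Its push-forward to $\XX$ restricts and specializes to $f_{*}[D]$ \cite[\S 20.3]{F}.
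\end{proof}

\begin{corollary}
For a Calabi--Yau threefold $X$ over a number field, the reduction map
\begin{equation*}
\CH^{2}(X_{\Qbar})\rightarrow\CH^{2}(X_{\Fbar})
\end{equation*}
is surjective at all but finitely many primes.
\end{corollary}

\begin{proof}
At almost every prime the reduction is again Calabi--Yau. Take for $R$ the strict henselization there.
\end{proof}

\begin{theorem}\label{kzero}
Let $\XX$ be smooth and projective over $W=W(\Fbar)$, with Calabi--Yau special fiber $X$. Put $X_{n}=\XX\otimes W/p^{n}$. Then $K_{0}(\XX)\rightarrow K_{0}(X_{n})$ is surjective for every $n\geq 1$. Hence $K_{0}(\XX)$ has dense image in $\varprojlim K_{0}(X_{n})$.
\end{theorem}

\begin{proof}
Take $A=W/p^{n}$ and $X_{A}=X_{n}$. The image of $K_{0}(\XX)$ is a subring $\Lambda$. By duality $H^{2}(\OO_{X})=0$, so line bundles on $X_{n}$ lift formally, and they algebraize by Grothendieck's existence theorem. Thus $\Lambda$ contains all line bundles. It also contains the structure sheaves of $A$-points, since these lift to $W$-points.

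Let $f:D\rightarrow X_{n}$ be a taut network over $A$. Embed $D$ in $X_{n}\times\PP^{M}$ as above. The Hilbert scheme is smooth over $W$ at the reduction of $D$, so $D$ itself lifts to a curve flat over $W$ and finite over $\XX$. Since $\XX$ is regular, the direct image of the structure sheaf of this curve has a class in $K_{0}(\XX)$. By flatness that class restricts to $[f_{*}\OO_{D}]$, which therefore lies in $\Lambda$.

If $C\subset X_{n}$ is a smooth curve over $A$, Theorem \ref{main} gives
\begin{equation*}
[\OO_{C}]=[f_{*}\OO_{D}]-[f_{*}\OO_{D'}]+\sum[\OO_{x}],
\end{equation*}
where $x$ runs over the images of the nodes on $C$. So $[\OO_{C}]\in\Lambda$.

Finally let $E$ be a vector bundle on $X_{n}$. After adding a trivial bundle and twisting, we may assume that $E$ has rank $\rho\geq 2$, that $H^{1}(E|_{X})=0$, and that $\rho-1$ sections of $E|_{X}$ become dependent along a smooth curve. Lift these sections to $X_{n}$, and let $C$ be the scheme of their maximal minors. The complex
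\begin{equation*}
0\rightarrow\OO^{\rho-1}\rightarrow E\rightarrow\det E
\end{equation*}
is exact modulo $p$. So it is exact, and its cokernel $\OO_{C}\otimes\det E$ is flat over $A$. Thus $C$ is smooth over $A$, and
\begin{equation*}
[E]=(\rho-1)+[\det E]\,(1-[\OO_{C}])\in\Lambda. \qedhere
\end{equation*}
\end{proof}

\part{Appendices}\label{part3}

\section{General position}

\begin{lemma}\label{uniform}
Let $T$ be of finite type over $k$, and let $Y$ be an irreducible variety. Let $B\subset T\times Y$ be constructible, with no fiber $B_{\tau}$ dense in $Y$. For general $(y_{1},\ldots,y_{M})\in Y^{M}$, each $B_{\tau}$ contains $y_{i}$ for at most $\dim T$ indices $i$.
\end{lemma}

\begin{proof}
Put $q=\dim T+1$. The set of $(\tau,y_{1},\ldots,y_{q})$ with all $y_{i}\in B_{\tau}$ has dimension at most $\dim T+q(\dim Y-1)<q\dim Y$. So it does not dominate $Y^{q}$.
\end{proof}

In characteristic zero put $F=F_{A}=\mathbb{Q}$. In characteristic $p$ put $F=\bigcup_{m}\mathbb{F}_{p^{2^{m}}}$ and $F_{A}=W_{n}(F)$. In both cases $F$ is infinite and every derivation of $k$ vanishes on it.

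\begin{lemma}\label{basis}
Given finitely many nonzero vectors of $V$, there is a basis in which all their coordinates are nonzero, and in which all $F$-rational points and lines of $P$ are good.
\end{lemma}

\begin{proof}
Start from any basis. Choose a nonzero polynomial $\Psi$ on $V\times V$ such that $\Psi(s,s')\neq 0$ implies that $\langle s\rangle$ and $\langle s,s'\rangle$ are good. Let $E\subset k$ be generated over $F$ by the coefficients of $\Psi$ and the coordinates of the given vectors $y$.

Consider the following polynomials in an $r\times r$ matrix $g$: the determinant, the coordinates of $\mathrm{adj}(g)y$, and $\Psi(gx,gx')$ for all independent $x,x'\in F^{r}$. They are nonzero, have coefficients in $E$, and have degree less than some fixed $b$.

The field $k$ contains elements of arbitrarily large degree over $E$. Take $\theta$ of degree at least $b^{r^{2}}$, and let the entries of $g$ be $\theta^{b^{i}}$ for $0\leq i<r^{2}$. None of the polynomials vanishes at $g$. Its columns form the required basis.
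\end{proof}

\section{The von Staudt calculus}\label{staudt}

Fix a basis $e_{1},\ldots,e_{r}$ of $V_{A}$. The \emph{frame} consists of the $e_{i}$ and their sum. Call a vector \emph{admissible} if each coordinate is a unit or zero and the first nonzero coordinate is $1$. We write $v(x)$ for the value of a motion on a vector $x$, taken modulo $x$. If $x$, $x'$ and $\alpha x+\beta x'$ form a bar, then
\begin{equation}
v(\alpha x+\beta x')\equiv\alpha v(x)+\beta v(x')\pmod{x,x'}. \label{bar}
\end{equation}
In such formulas scalars and vectors are reduced to $k$.

\begin{lemma}\label{vs}
Every finite set $Y$ of admissible vectors lies, together with the frame, in a connected configuration $Z(Y)$ whose motions are induced by connections. If $Y$ is defined over $F_{A}$, then so is $Z(Y)$.
\end{lemma}

\begin{proof}
We choose a finite set $T\subset A^{\times}\cup\{0\}$ containing $0$, $1$ and the coordinates of $Y$.

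In characteristic $p$ take $T=W_{n}(\mathbb{F}_{q})^{\times}\cup\{0\}$ for a suitable $q>p$, with $\mathbb{F}_{q}\subset F$ if $Y$ is defined over $F_{A}$. In characteristic zero take a finite presentation of the ring generated by the coordinates. Write each relation as an equality between two sums of monomials with coefficient one, and include in $T$ all the partial products and partial sums which occur.

Let $Z(Y)$ consist of all admissible vectors in $T^{r}$. Let its bars be all collinear triples with distinct reductions. The bars $\{x,\,x-x_{j}e_{j},\,e_{j}\}$ show that it is connected.

Let $v$ be a motion. After subtracting a linear map we have $v(e_{i})=0$ for all $i$. By \eqref{bar},
\begin{equation*}
v(e_{i}+te_{j})=\delta_{ij}(t)e_{j}\qquad (i<j,\ t\in T)
\end{equation*}
for functions $\delta_{ij}:T\rightarrow k$ with $\delta_{ij}(0)=0$. After subtracting a diagonal map we also have $\delta_{1j}(1)=0$. We claim that
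\begin{equation*}
v\Bigl(e_{i}+\sum\nolimits_{j>i}t_{j}e_{j}\Bigr)=\sum\nolimits_{j>i}\delta_{ij}(t_{j})e_{j}.
\end{equation*}
Indeed, if two of the $t_{j}$ are nonzero, the vector $x$ on the left lies on two distinct bars $\{x,\,x-t_{j}e_{j},\,e_{j}\}$. The claim follows by induction on the number of nonzero coordinates.

For $i<j<l$, the bar formed by $e_{i}$, $e_{j}+be_{l}$ and $e_{i}+ae_{j}+abe_{l}$ now gives
\begin{equation*}
\delta_{il}(ab)=b\,\delta_{ij}(a)+a\,\delta_{jl}(b)\qquad (a,b,ab\in T).
\end{equation*}
Taking $i=1$ and $a=b=1$ shows that $\delta_{jl}(1)=0$. Taking $a=1$, and then $b=1$, shows that all the $\delta_{ij}$ are one function $\delta$. This function satisfies the Leibniz rule on $T$. The bar formed by $e_{1}+ae_{2}$, $e_{2}+e_{3}$ and $e_{1}+(a+b)e_{2}+be_{3}$ gives
\begin{equation*}
\delta(a+b)=\delta(a)+\delta(b)\qquad (a,b,a+b\in T).
\end{equation*}
(For $a=0$ in the first formula and $b=0$ in the second there is nothing to prove.)

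In characteristic zero, these rules and the choice of $T$ show that $\delta$ is the restriction of a derivation of the ring generated by the coordinates. That derivation extends to $k$.

In characteristic $p$ we show that $\delta=0$. The map $t\mapsto\delta(t)/t$ is a homomorphism from the units in $T$ to the additive group of $k$, so it kills the Teichm\"uller units. Those Teichm\"uller units $\tau$ whose reduction is not in $\mathbb{F}_{p}$ generate $W_{n}(\mathbb{F}_{q})$ additively. So any element $1+pw$ can be reached from $1$ by adding such units $\tau$, each $p$ times in succession. All the partial sums are units, so additivity gives $\delta(1+pw)=0$. Hence $\delta=0$.

In both cases $v(x)=\delta x$ for all $x$ in $Z(Y)$.
\end{proof}

The configuration $Z(Y)$ need not be good. We therefore move it into general position and recover $Y$ from the translates.

\begin{proof}[Proof of Proposition \ref{config}]
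Let $Y$ be the given set of good points. Choose a basis as in Lemma \ref{basis} and lift it to $V_{A}$. Then the points of $Y$ are represented by admissible vectors.

In characteristic zero, add to $Y$ the vectors $e_{1}+te_{2}$, where $t$ runs over a transcendence basis of $k$. All but finitely many points of the line $\langle e_{1},e_{2}\rangle$ are good. So, after adding integers to the elements $t$, we may assume these vectors are good.

Choose matrices $\gamma_{1},\gamma_{2}$ over $F_{A}$ with general reductions, and let $g$ run over
\begin{equation*}
\gamma_{1},\qquad 1+\gamma_{1},\qquad\gamma_{2},\qquad 1+\gamma_{2}.
\end{equation*}
Since $F$ is infinite, we may impose the following nonempty open conditions. Each $g$ is invertible, $gZ(Y)$ is good, and the translates of the frame by $g$ have unit coordinates. For $y\in Y$, the lines $\langle y,\gamma_{i}y\rangle$ are good and $y,\gamma_{1}y,\gamma_{2}y$ are independent. For each added vector $y=e_{1}+te_{2}$, the six vectors
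\begin{equation}
y,\quad\gamma_{1}y,\quad\gamma_{2}y,\quad e_{2},\quad\gamma_{1}e_{2},\quad\gamma_{2}e_{2} \label{six}
\end{equation}
are independent.

Let $Z_{0}$ be the configuration which Lemma \ref{vs} attaches to the four translated frames. It is defined over $F_{A}$, so it is good. Glue the four configurations $gZ(Y)$ to $Z_{0}$ along their frames. Adjoin the points of $Y$ and the bars
\begin{equation*}
\{y,\ \gamma_{i}y,\ (1+\gamma_{i})y\}\qquad (y\in Y,\ i=1,2).
\end{equation*}
The result is good and connected.

Let $v$ be a motion of it. Derivations vanish on $F$, so after subtracting a linear map we may assume that $v=0$ on $Z_{0}$. On $gZ(Y)$ we have $v(gx)=g(a_{g}x+\delta_{g}x)$ for a linear map $a_{g}$ and a derivation $\delta_{g}$. Since the frame does not move, $a_{g}$ is scalar and may be omitted. By \eqref{bar},
\begin{equation}
v(y)\equiv(1+\gamma_{i})\,\delta_{1+\gamma_{i}}y-\gamma_{i}\,\delta_{\gamma_{i}}y\pmod{y,\gamma_{i}y}. \label{transfer}
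\end{equation}
For $y=e_{1}+te_{2}$ we have $\delta_{g}y=\delta_{g}(t)e_{2}$. Compare \eqref{transfer} for $i=1$ and $i=2$. The independence of \eqref{six} shows that the four elements $\delta_{g}(t)$ are equal. So the four derivations agree on a transcendence basis, and are one derivation $\delta$. In characteristic $p$ they are all zero.

Now \eqref{transfer} says that $v(y)\equiv\delta y$ modulo each of two distinct lines through $y$. Hence $v(y)=\delta y$. Also $v(gx)=g\,\delta x=\delta(gx)$, and both $v$ and $\delta$ vanish on $Z_{0}$. So the motion is induced by $\delta$.
\end{proof}

\end{document}
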